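\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\E{\mathbb{E}}
\def\F{\mathcal{F}}
\def\Zh{\widehat{\mathbb{Z}}}
\newcommand{\ord}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[Directional maximal functions along polynomials and primes]
{Directional maximal functions along polynomials and primes: a local-global principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider maximal averages on $\Z^d$ along $P(n)v$, where $P$ is an integer polynomial, $n$ runs over the integers or the primes, and $v$ ranges over a set of lattice vectors of length at most $A$. In the plane, for every such set, the $\ell^r$ norm of the supremum over all large scales is $O(A^\epsilon)$ if $r\geq 2\kappa$, where $\kappa$ is a ramification index of $P$. This range is sharp. It includes $r=2$ for the integers, the primes and the squares. In $\Z^3$ we obtain the same bound in the sharp range $r\geq 3\kappa$ for all sets in general position. In any dimension, the bound for sets in general position holds if and only if $r\geq d\kappa$ and the Euclidean Nikodym maximal estimate holds on $L^r(\R^d)$.
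\end{abstract}

\maketitle

\section{Introduction}
A finite set $V$ of non-zero vectors in $\R^d$ determines the maximal function
\[
M_VF(y)=\max_{v\in V}\sup_{L>0}\frac1{2L}\int_{-L}^L|F(y-tv)|\,dt .
\]
For $d=2$ its norm on $L^2$ is $O(\log 2|V|)$ for every $V$, by a theorem of Katz \cite{Ka}. In higher dimensions sharp $L^2$ bounds involve a power of $|V|$, see \cite{De,DP}, and the critical exponent is expected to be $d$. This is tied to the Kakeya problem. Let $\mathcal N_\delta F(y)$ be the largest average of $|F|$ over a tube of length $1$ and radius $\delta$ centered at $y$. We say that $\mathrm N(d,r)$ holds if
\[
\|\mathcal N_\delta F\|_{L^r(\R^d)}\leq C_\epsilon\,\delta^{-\epsilon}\|F\|_{L^r(\R^d)}\qquad\text{for all }\epsilon>0,\ 0<\delta<1 .
\]
Tao \cite{Ta1} showed that $\mathrm N(d,d)$ is equivalent to the Kakeya maximal conjecture in $\R^d$. It implies $\mathrm N(d,r)$ for all $r\geq d$. The case $d=2$ is due to C\'ordoba \cite{Co}. The case $d=3$ is proved in a recent preprint of OpenAI \cite{OAI}, which builds on the solution of the Kakeya set conjecture by Wang and Zahl \cite{WZ}.

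To describe the discrete problem, fix a polynomial $P\in\Z[n]$ of degree $D\geq1$. Let $w=1$ (the \emph{integer case}), or let $w(n)=\log n$ for prime $n$ and $w(n)=0$ otherwise (the \emph{prime case}). For an integer $A\geq2$ and a non-empty set
\begin{equation}\label{V}
V\subseteq\{v\in\Z^d:0<|v|\leq A\}
\end{equation}
put
\[
\mathcal A_{V,k}f(x)=\max_{v\in V}\Big|2^{-k}\sum_{1\leq n\leq 2^k}w(n)f(x-P(n)v)\Big| .
\]
Cladek and Krause \cite{CK} asked whether an analogue of Katz's theorem holds on $\Z^2$ once $k$ is large. They constructed special sets $V$, with prescribed prime factorizations, for which the $\ell^2$ norm in the integer case is $O(|V|^\epsilon)$ at each large scale. For $P(n)=n$ they also allowed a supremum over scales. Cladek, Durcik, Krause and Madrid \cite{CDKM} proved the latter bound along the primes, for the same special sets. These papers left open the cases of general $V$, of the supremum over scales for the squares, and of higher dimensions.

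We address these three questions together. Two parameters enter the answer. Let $K(V)$ be the largest number of distinct lines $\R v$, $v\in V$, contained in one hyperplane. In the plane $K(V)=1$ for every $V$. We say that $V$ is in \emph{general position} if any $d$ or fewer of its elements are linearly independent, in which case $K(V)\leq d-1$. The second parameter is
\[
\kappa=\max\big\{\operatorname{ord}_{n=z}\,(P(n)-P(z)):\ z\in\C,\ P(z)\neq0\big\},
\]
where in the prime case we also require $z\neq0$. Thus $\kappa=1$ for $P(n)=n^D$ in both cases. For $P(n)=n^D+1$ one has $\kappa=D$ along the integers and $\kappa=1$ along the primes.

\begin{theorem}\label{main}
Let $d\geq2$ and $d\kappa\leq r<\infty$, and assume $\mathrm N(d,r)$. There is a constant $C_1=C_1(d,P)$ such that for every $\epsilon>0$ and every $V$ as in \eqref{V},
\[
\big\|\sup_{k\geq A^{C_1}}\mathcal A_{V,k}f\big\|_{\ell^r(\Z^d)}\leq C_\epsilon\,A^\epsilon K(V)^{1/r}\|f\|_{\ell^r(\Z^d)} .
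\]
The constant $C_\epsilon$ depends only on $\epsilon,d,P,r$.
\end{theorem}

Inserting the results of \cite{Co} and \cite{OAI} gives the following.

\begin{corollary}\label{cor}
The operator $\sup_{k\geq A^{C_1}}\mathcal A_{V,k}$ has norm $O_\epsilon(A^\epsilon)$
\begin{enumerate}
\item on $\ell^r(\Z^2)$, $2\kappa\leq r<\infty$, for every $V$ as in \eqref{V};
\item on $\ell^r(\Z^3)$, $3\kappa\leq r<\infty$, for every such $V$ in general position.
\end{enumerate}
\end{corollary}

In particular, the $\ell^2(\Z^2)$ bound along the squares holds with the supremum over scales, even when $V$ consists of all non-zero lattice vectors of length at most $A$. Both hypotheses of Theorem \ref{main} are necessary, already at a single scale.

\begin{theorem}\label{converse}
Let $d\geq2$ and $1\leq r<\infty$. Suppose that
\[
\liminf_{k\to\infty}\|\mathcal A_{V,k}\|_{\ell^r\to\ell^r}\leq C_\epsilon A^\epsilon
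\]
for all $\epsilon>0$, all $A$, and all $V$ as in \eqref{V} in general position. Then $r\geq d\kappa$ and $\mathrm N(d,r)$ holds.
\end{theorem}

Hence, for the integers, the primes or the squares, the $\ell^d(\Z^d)$ estimate for sets in general position is equivalent to the Kakeya maximal conjecture in $\R^d$. The condition $r\geq d\kappa$ is a $p$-adic obstruction which the special sets of \cite{CK} do not detect. For example, in the integer case the $\ell^2(\Z^2)$ estimate for all $V$ holds exactly when $P$ has a single complex root. It holds for $n^2$ and fails for $n^2+1$.

The proof uses the circle method to pass to a product operator on $\R^d\times\prod_p\Z_p^d$. This follows the sampling principle of Magyar, Stein and Wainger \cite{MSW}, in the adelic form explained by Tao \cite{Ta2}. In \cite{CK,CDKM} the set $V$ is designed so that the multipliers of many directions overlap only near the origin. For a general set they overlap near many rational points, and each prime contributes its own Nikodym problem. A single prime can be treated with Dhar's maximal inequality \cite{Dh}, which extends Arsovski's solution of the $p$-adic Kakeya conjecture \cite{Ar}.

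The main difficulty is to combine the primes. Each costs a factor larger than one, and their number is a power of $A$. We prove a tensorization inequality (Lemma \ref{tensor}) which shows that, once the frequencies with denominator $q$ are damped by $q^{-\epsilon}$, every large prime costs a factor of exactly one. It is a maximal function version of the inequalities of Rosenthal \cite{Ro} and Bourgain \cite{Bo1} on product spaces. Related scalar inequalities underlie the Ionescu--Wainger theorem \cite{IW,Ta2}.

Theorem \ref{main} has two limitations. First, we do not know whether the factor $K(V)^{1/r}$ can be removed when $d\geq3$. It is harmless for a random set of at most $A$ vectors, since a union bound then gives $K(V)\leq\log A$ with probability tending to one. Second, our threshold for $k$ is polynomial, as in \cite{CDKM}, while the one in \cite{CK} is logarithmic.

\section{Proof of Theorem \ref{main}}\label{sec:main}
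We put $e(t)=e^{2\pi it}$ and take Fourier transforms with the kernel $e(-x\cdot\beta)$. Implicit constants may depend on $d,P,r,\epsilon$, but never on $A$, $V$ or a prime $p$. The value of $\epsilon$ may change from line to line. We fix a smooth even function $\chi$ with $\mathbf 1_{[-1,1]}\leq\chi\leq\mathbf 1_{[-2,2]}$. We also fix an even Schwartz function $\psi>0$ with $\int\psi=1$ and $\operatorname{supp}\widehat\psi\subseteq[-1,1]$, and set $\psi_L(t)=L^{-1}\psi(t/L)$.

Let $\Zh=\prod_p\Z_p$. Compact groups carry their Haar probability measures. All functions on $\Zh^d$ will be locally constant, that is, functions on some $(\Z/q\Z)^d$. The characters of $\Zh^d$ are indexed by $\beta\in(\Q/\Z)^d$, and $\ord\beta$ denotes the order of $\beta$.

The argument in dimension $d$ uses its own one-dimensional case. In Sections \ref{sec:main} and \ref{sec:finite} we therefore allow $d=1$, with $r\geq\max(2,d\kappa)$ throughout. For $d=1$ no Euclidean hypothesis is needed, and $K=K(V)$ equals zero.

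We begin with the multipliers
\[
m_k(\alpha)=2^{-k}\sum_{1\leq n\leq2^k}w(n)e(-\alpha P(n)).
\]
Let $\Omega_p=\Z_p$ in the integer case and $\Omega_p=\Z_p^\times$ in the prime case. Let $\sigma_p$ be the image under $P$ of the uniform probability measure on $\Omega_p$, and let $\sigma=\prod_p\sigma_p$. With $a_D$ the leading coefficient of $P$, put
\[
G(\alpha)=\int_{\Zh}e(-\alpha t)\,d\sigma(t)\quad(\alpha\in\Q/\Z),\qquad
\Phi(\theta)=\int_0^1e(-a_D\theta t^D)\,dt\quad(\theta\in\R).
\]
So $G(a/q)$ is the mean of $e(-aP(n)/q)$ over all residues, or all reduced residues, modulo $q$. Let $\mathcal R_s$ be the set of rationals with reduced denominator in $[2^s,2^{s+1})$, and define
\[
m_{k,s}(\alpha)=\sum_{a/q\in\mathcal R_s}G(a/q)\,\Phi\big(2^{Dk}(\alpha-a/q)\big)\,\chi\big(2^{2s+5}(\alpha-a/q)\big).
\]
The next lemma collects standard facts. References are given in Appendix \ref{app:circle}.

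\begin{lemma}[\cite{Bo2,Hua,Tr}]\label{circle}
There is $c=c(P)\in(0,1)$ such that
\begin{align}
|G(\alpha)|&\lesssim\ord\alpha^{-c},\label{gauss}\\
\Big\|m_k-\sum_{s\geq0}m_{k,s}\Big\|_\infty&\lesssim k^{-2},\label{approx}\\
\big\|\sup_{k\geq1}|\F^{-1}(m_{k,s}\widehat g)|\big\|_{\ell^2(\Z)}&\lesssim2^{-cs}\|g\|_{\ell^2(\Z)}.\label{tail}
\end{align}
\end{lemma}

Let $H$ be the least power of two with $H^c\geq(3A)^d$, and put
\[
Q=H!,\qquad k_0=20H^2 .
\]
Then $|V|\leq H^c$ and $k_0\leq A^{C_1}$ for a suitable $C_1$. We keep the same $H$ and $Q$ when we invoke the case $d=1$. This is legitimate because we only use that $H^c\geq (3A)^d$ and that $H$ is bounded by a fixed power of $A$. Define
\[
\nu(n)=Q\,\sigma(n+Q\Zh)=\sum_{a\bmod Q}G(a/Q)e(an/Q)\geq0
\]
and
\[
B_{v,L}f(x)=\sum_{n\in\Z}\nu(n)\psi_L(n)f(x-nv),\qquad
\mathcal B_Vf=\max_{v\in V}\sup_{L\geq Q^{10}}|B_{v,L}f| .
\]
By Poisson summation, $B_{v,L}$ has the multiplier
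\begin{equation}\label{Bmult}
\sum_{a\in\Z}G(a/Q)\,\widehat\psi\big(L(v\cdot\beta-a/Q)\big).
\end{equation}

\begin{lemma}\label{model}
For $f\geq0$ one has $\|\sup_{k\geq k_0}\mathcal A_{V,k}f\|_r\lesssim\|\mathcal B_Vf\|_r+\|f\|_r$.
\end{lemma}

This is deduced from Lemma \ref{circle} in Appendix \ref{app:circle}. It remains to prove, for finitely supported $f$, that
\begin{equation}\label{goal}
\|\mathcal B_Vf\|_{\ell^r(\Z^d)}\lesssim A^\epsilon(1+K)^{1/r}\|f\|_{\ell^r(\Z^d)} .
\end{equation}
We use one estimate on $\R^d$ and one on $\Zh^d$. For the second, set
\[
T_vf(z)=\int_{\Zh}f(z-tv)\,d\sigma(t).
\]
This operator has the multiplier $G(v\cdot\beta)$.

\begin{lemma}\label{real}
If $\mathrm N(d,r)$ holds, then $\|M_VF\|_{L^r(\R^d)}\lesssim A^\epsilon(1+K)^{1/r}\|F\|_{L^r(\R^d)}$.
\end{lemma}

\begin{lemma}\label{finite}
One has $\|\max_{v\in V}|T_vf|\|_{L^r(\Zh^d)}\lesssim A^\epsilon(1+K)^{1/r}\|f\|_{L^r(\Zh^d)}$.
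\end{lemma}

Lemma \ref{real} is proved in Appendix \ref{app:real}. Lemma \ref{finite} is the main step. It is unconditional in every dimension and is proved in Section \ref{sec:finite}.

Let $U$ contain one primitive lattice vector from each line $\R v$, $v\in V$. Every $v\in V$ has the form $mu$ with $u\in U$ and $1\leq|m|\leq A$. Any $K+1$ elements of $U$ span $\R^d$. If the rows of a $d\times d$ matrix $Y$ are independent elements of $U$, then Hadamard's inequality shows that
\begin{equation}\label{cramer}
1\leq|\det Y|\leq A^d,\quad\text{and $(\det Y)Y^{-1}$ has integer entries of size at most $A^{d-1}$.}
\end{equation}
Let $\Pi$ and $\Pi_u$, $u\in U$, be the operators on $\Z^d$ with the multipliers
\[
\sum_{a\in\Z^d}\prod_{i=1}^d\chi\big(Q^8(\beta_i-a_iQ^{-3})\big)\qquad\text{and}\qquad
\sum_{a\in\Z}\chi\big(Q^{10}(u\cdot\beta-aQ^{-2})\big).
\]
By Poisson summation their kernels have $\ell^1$ norm $O(1)$. We split $f$ into $f_1=\Pi f$ and $f_2=f-\Pi f$.

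\subsection{Minor arc term $\mathcal B_Vf_2$}
Suppose the multipliers of $\Pi_u$ are non-zero at $\beta$ for $d$ independent vectors $u$. Their determinant divides $Q$. By \eqref{cramer}, each coordinate of $\beta$ is then within $2dA^{d-1}Q^{-10}\leq Q^{-8}$ of $Q^{-3}\Z$, so the multiplier of $\Pi$ equals one at $\beta$. Thus at most $K$ of the multipliers of $\Pi_u(1-\Pi)$ are non-zero at any point. Interpolating the resulting $\ell^2$ bound with the $\ell^\infty$ bound gives
\begin{equation}\label{overlap}
\sum_{u\in U}\|\Pi_uf_2\|_r^r\lesssim K\|f\|_r^r .
\end{equation}

If $v=mu$ and $L\geq Q^{10}$, then $B_{v,L}=B_{v,L}\Pi_u$ by \eqref{Bmult}, since $m$ divides $Q$. For $d=1$ it follows that $\mathcal B_Vf_2=0$, so the next subsection alone proves \eqref{goal} in dimension one. For $d\geq2$ we apply that one-dimensional result, with the set $\{m:1\leq|m|\leq A\}$, on each coset of $\Z u$. Together with \eqref{overlap} it yields
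\[
\|\mathcal B_Vf_2\|_r^r\leq\sum_{u\in U}\Big\|\max_{1\leq|m|\leq A}\sup_{L\geq Q^{10}}|B_{mu,L}\Pi_uf_2|\Big\|_r^r\lesssim A^\epsilon K\|f\|_r^r .
\]

\subsection{Major arc term $\mathcal B_Vf_1$}
Put $q=Q^3$. For $y\in\R^d$ and $z\in(\Z/q\Z)^d$ define
\[
F(y,z)=\sum_{a\in(\Z/q\Z)^d}e(a\cdot z/q)\int_{[-2Q^{-8},2Q^{-8}]^d}\widehat{f_1}(a/q+\theta)e(\theta\cdot y)\,d\theta ,
\]
so that $f_1(x)=F(x,x)$. For $\theta$ in this cube we have $|v\cdot\theta|\leq Q^{-7}$. Hence at $\beta=a/q+\theta$ the multiplier \eqref{Bmult} equals
\[
\mathbf 1_{Q^{-1}\Z}(v\cdot a/q)\,G(v\cdot a/q)\,\widehat\psi(Lv\cdot\theta).
\]
Let $T_v'$ be the composition of $T_v$ with the average over $Q\Zh v$, acting in the variable $z$. We have shown that $B_{v,L}f_1(x)=F_{v,L}(x,x)$, where
\[
F_{v,L}(y,z)=\int_\R\psi_L(t)\,T_v'F(y-tv,z)\,dt .
\]
With $M_V$ acting in the variable $y$, this gives
\begin{equation}\label{product}
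|F_{v,L}|\lesssim M_V\big(\max_{v'\in V}|T'_{v'}F|\big).
\end{equation}
The multiplier of $T_v-T_v'$ vanishes unless $\ord{v\cdot\beta}>H$, so it is $O(H^{-c})$ by \eqref{gauss}. Since $|V|\leq H^c$, the operator $\max_v|T_v-T_v'|$ has norm $O(1)$ on $L^2$. The same is true on $L^\infty$, hence on $L^r$. Therefore Lemma \ref{finite} also holds for $T_v'$.

We now use sampling, as in \cite{MSW}. Let $g$ be a Schwartz function on $\R^d$ with values in a finite-dimensional normed space, with $\widehat g$ supported in $[-\frac1{4q},\frac1{4q}]^d$. Then
\begin{equation}\label{sampling}
q^d\sum_{x\in z+q\Z^d}\|g(x)\|^r\sim\int_{\R^d}\|g(y)\|^r\,dy,
\end{equation}
with constants independent of the space. Indeed, one may assume $q=1$ and $z=0$. Both inequalities then follow from $g=g*\vartheta=\sum_xg(x)\vartheta(\cdot-x)$, where $\widehat\vartheta$ is smooth, equals one on $[-\frac14,\frac14]^d$ and is supported in $(-\frac12,\frac12)^d$.

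Apply \eqref{sampling} to $(F_{v,L}(\cdot,z))_{v,L}$ with the maximum norm, for finitely many $L$, and average over $z$. By monotone convergence, \eqref{product}, and Lemmas \ref{real} and \ref{finite},
\[
\|\mathcal B_Vf_1\|_r\lesssim\Big\|\max_v\sup_L|F_{v,L}|\Big\|_{L^r(\R^d\times\Zh^d)}\lesssim A^\epsilon(1+K)^{2/r}\|F\|_{L^r(\R^d\times\Zh^d)} .
\]
By \eqref{sampling} again, $\|F\|_r\lesssim\|f_1\|_r\lesssim\|f\|_r$. This proves \eqref{goal} when $K=O(1)$, which covers $d=1$ and Corollary \ref{cor}.

For general $K$ we must avoid paying the factor $K^{1/r}$ twice. The proof of Lemma \ref{finite} provides operators $\Gamma$ and $\Gamma_u'$ in the variable $z$ such that, for $v=mu$,
\begin{equation}\label{split}
T_v=T_v\Gamma+T_v\Gamma'_u+\mathcal E_v
\end{equation}
and
\begin{equation}\label{splitbounds}
\big\|\max_v|T_v\Gamma f|\big\|_r+\big\|\max_v|\mathcal E_vf|\big\|_r\lesssim A^\epsilon\|f\|_r,\qquad
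\sum_{u\in U}\Big\|\max_{1\leq|m|\leq A}|T_{mu}\Gamma_u'f|\Big\|_r^r\lesssim A^\epsilon K\|f\|_r^r .
\end{equation}
We absorb $T_v'-T_v$ into $\mathcal E_v$. For the first and third terms of \eqref{split} we argue as in \eqref{product}, and $K$ enters only through Lemma \ref{real}. The contribution of the second term to $F_{mu,L}$ is at most a constant times $M_{\{u\}}(\max_{m'}|T_{m'u}\Gamma_u'F|)$. The operator $M_{\{u\}}$ has norm $O(1)$ on $L^r$, so we may sum the $r$-th powers over $u$ using \eqref{splitbounds}. This proves \eqref{goal} and Theorem \ref{main}.

\section{Proof of Lemma \ref{finite}}\label{sec:finite}
We have $T_v=\bigotimes_pT_{v,p}$, where $T_{v,p}f(z)=\int f(z-tv)\,d\sigma_p(t)$ on $\Z_p^d$. We first bound one factor, then combine the factors at small denominators, and finally treat large denominators.

\subsection{A single prime}
\begin{lemma}\label{local}
For every prime $p$, every $j\geq1$ and every $f$ on $(\Z/p^j\Z)^d$,
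\[
\big\|\max_{v\in\Z^d}T_{v,p}|f|\big\|_r\lesssim(\log 2p^j)^4\|f\|_r .
\]
\end{lemma}

\begin{proof}
Write $Z=\Z/p^j\Z$ and
\[
\mathcal Mf(x)=\max_{v\in Z^d}p^{-j}\sum_{t\in Z^\times}|f(x-tv)| .
\]
We first claim that
\begin{equation}\label{nik}
\|\mathcal Mf\|_d\lesssim j^2\|f\|_d .
\end{equation}
A non-zero $v$ is $p^i$ times a vector with a unit coordinate, for some $i<j$. For fixed $i$ we work on the cosets of $p^iZ^d\cong(\Z/p^{j-i}\Z)^d$. After permuting coordinates and multiplying $v$ by a unit, it suffices to prove the bound $O(j)$ for the maximum over $v=(1,v')$. This is trivial for $d=1$, so let $d\geq2$.

For $g\geq0$ on $Z^d$ and $\omega\in\mathbb P^{d-1}(Z)$, let $g^*(\omega)$ be the largest sum of $g$ over a line with direction $\omega$. Dhar \cite[Theorem 1.6]{Dh} proves that for integer-valued $g$,
\[
\E_\omega\,g^*(\omega)^d\leq\big(2\lceil\log_p\max g^*+\log_pd\rceil\big)^d\sum_xg(x)^d .
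\]
For general $g\geq0$, normalize $\max g=p^j$ and round up. This increases $\sum g^d$ by a factor of at most $2^{d+1}$ and leaves $\max g^*\leq p^{2j}$. The directions $(1,y)$ form at least half of $\mathbb P^{d-1}(Z)$, so
\[
\E_{y\in Z^{d-1}}\,g^*(1,y)^d\lesssim j^d\sum_xg(x)^d .
\]
We use the projective change of variables from \cite{Ta1}. Fix $x_1\in Z$. Let $g(\tau,z)=|f(x_1-1/\tau,z/\tau)|$ for $\tau\in Z^\times$, and let $g=0$ otherwise. Then
\[
\sum_{t\in Z^\times}|f(x_1-t,y-tv')|=\sum_{\tau\in Z}g(\tau,\tau y-v')\leq g^*(1,y),
\]
and $\sum g^d\leq p^{jd}\|f\|_d^d$. Averaging over $y$ and $x_1$ proves \eqref{nik}.

Next we show that for $a\geq0$ and a non-empty open set $S\subseteq\Z_p^\times$,
\begin{equation}\label{values}
\big|\{n\in\Omega_p:P(n)\in p^aS\}\big|\lesssim|S|^{1/\kappa},
\end{equation}
where $|\cdot|$ is Haar measure on $\Z_p$. Let $P_0\in\Z[n]$ be a primitive squarefree polynomial whose roots are the zeros $z$ of $P'$ with $P(z)\neq0$, omitting $z=0$ in the prime case. Take $P_0=1$ if there are none. By the definition of $\kappa$, the derivative $P'$ divides $PP_0^{\kappa-1}$ in $\Q[n]$ in the integer case, and it divides $n^DPP_0^{\kappa-1}$ in the prime case. Clearing denominators gives, uniformly in $p$,
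\[
|P'(n)|_p\gtrsim|P(n)|_p\,|P_0(n)|_p^{\kappa-1}\qquad(n\in\Omega_p).
\]
Let $\tau=|S|^{1/\kappa}$. Since $P_0$ is squarefree, Hensel's lemma shows that it has $O(1)$ roots modulo any prime power. So the set where $|P_0|_p\leq\tau$ has measure $O(\tau)$. On the rest of the set in \eqref{values} we have $|P'|_p\gtrsim p^{-a}\tau^{\kappa-1}$. As $P$ is at most $D$-to-one, the change of variables formula gives
\[
\int_{\Z_p\cap P^{-1}(p^aS)}|P'(n)|_p\,dn\leq Dp^{-a}|S| .
\]
The rest therefore has measure $O(|S|\tau^{1-\kappa})=O(\tau)$, which proves \eqref{values}.

Fix $x$, $v$ and $a<j$, and let $h(t)=|f(x-tp^av)|$ for $t\in\Z_p^\times$. Then $\|h\|_\kappa^\kappa\leq\mathcal M(|f|^\kappa)(x)$ and $\|h\|_\infty\leq p^j\|h\|_\kappa$. By \eqref{values} and Chebyshev's inequality, the $n$ with $|P(n)|_p=p^{-a}$ contribute to $T_{v,p}|f|(x)$ at most a constant times
\[
\int_0^{\|h\|_\infty}|\{h>\lambda\}|^{1/\kappa}\,d\lambda\leq\int_0^{p^j\|h\|_\kappa}\min\Big(1,\frac{\|h\|_\kappa}\lambda\Big)d\lambda=(1+\log p^j)\|h\|_\kappa .
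\]
The $n$ with $p^j\mid P(n)$ contribute at most $|f(x)|$. Hence
\[
\max_vT_{v,p}|f|\lesssim|f|+j\log(2p^j)\,\mathcal M(|f|^\kappa)^{1/\kappa}.
\]
Since $r/\kappa\geq d$, the bound \eqref{nik} also holds on $L^{r/\kappa}$ by interpolation with $L^\infty$. The lemma follows.
\end{proof}

\subsection{Tensorization}
Let $r\leq\rho<\infty$. For a family $a=(a_v)_{v\in V}$ in a Hilbert space we write $\|a\|_{\ell^\rho}=(\E_{v\in V}|a_v|^\rho)^{1/\rho}$, where $\E_{v\in V}$ is the uniform average.

\begin{lemma}\label{tensor}
For $2\leq r\leq\rho<\infty$ there is $\gamma=\gamma(r,\rho)>0$ with the following property. Let $X_1,\dots,X_n$ be finite probability spaces with expectations $E_1,\dots,E_n$. For $v\in V$ let $W_{v,i}$ be a linear operator on functions on $X_i$ with $E_iW_{v,i}=W_{v,i}E_i=0$. Assume that
\begin{equation}\label{small}
\|W_{v,i}\|_{L^2\to L^2}\leq\gamma,\qquad\|(W_{v,i}F_v)_v\|_{L^r(\ell^\rho)}\leq\gamma\|(F_v)_v\|_{L^r(\ell^\rho)}
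\end{equation}
for all families of Hilbert space valued functions $F_v$ on $X_i$. Then the operators $S_v=\bigotimes_{i=1}^n(E_i+W_{v,i})$ satisfy
\[
\|(S_vf)_v\|_{L^r(\ell^\rho)}\leq\|f\|_{L^r}
\]
for every Hilbert space valued $f$ on $X_1\times\dots\times X_n$.
\end{lemma}

\begin{proof}
For $t\geq2$ the Hessian of $|x|^t$ on a Hilbert space is comparable to $|x|^{t-2}$ times the identity. Taylor's formula thus gives
\begin{equation}\label{taylor}
|x+y|^t-|x|^t-t|x|^{t-2}\operatorname{Re}(x,y)\sim_t|x|^{t-2}|y|^2+|y|^t .
\end{equation}
We derive two inequalities from this.

Let $a=(a_v)$ be a fixed family and $b=(b_v)$ a random family with mean zero. We claim that for some $C=C(r,\rho)\geq1$,
\begin{equation}\label{upper}
\E\|a+b\|_{\ell^\rho}^r\leq\|\tilde a\|_{\ell^\rho}^r+C\,\E\|b\|_{\ell^\rho}^r,\qquad\tilde a_v=(|a_v|^2+C\,\E|b_v|^2)^{1/2}.
\end{equation}
We may assume $\|a\|_{\ell^\rho}=1$. Put $\lambda(b)=\E_v|a_v|^{\rho-2}\operatorname{Re}(a_v,b_v)$, so that $|\lambda(b)|\leq\|b\|_{\ell^\rho}$. Then
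\[
\|a+b\|_{\ell^\rho}^r\leq1+r\lambda(b)+C\,\E_v|a_v|^{\rho-2}|b_v|^2+C\|b\|_{\ell^\rho}^r .
\]
For $\|b\|_{\ell^\rho}>1$ this holds as soon as $C\geq2^r+r$. For $\|b\|_{\ell^\rho}\leq1$ it follows by averaging \eqref{taylor} with $t=\rho$ over $v$ and using $x^{r/\rho}\leq1+\frac r\rho(x-1)$. On taking expectations, the linear term vanishes. Moreover, by H\"older's inequality and $\|\tilde a\|_{\ell^\rho}\geq1$,
\[
1+C\,\E_v\big(|a_v|^{\rho-2}\,\E|b_v|^2\big)=\E_v|a_v|^{\rho-2}\tilde a_v^2\leq\|\tilde a\|_{\ell^\rho}^2\leq\|\tilde a\|_{\ell^\rho}^r .
\]
This proves \eqref{upper}.

Next let $g$ be a fixed vector and $h$ a random vector with mean zero. For small enough $\tau=\tau(r)>0$,
\begin{equation}\label{lower}
(|g|^2+\tau\,\E|h|^2)^{r/2}+\tau\,\E|h|^r\leq\E|g+h|^r .
\end{equation}
Indeed, let $J=|g|^{r-2}\E|h|^2+\E|h|^r$. The left side is at most $|g|^r+O(\tau J)$. By \eqref{taylor} with $t=r$, the right side exceeds $|g|^r$ by at least a positive multiple of $J$.

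Choose $\gamma\leq1$ with $C\gamma^2\leq\tau$. We induct on $n$, for all Hilbert spaces $\mathcal H$ at once. The case $n=0$ is an equality. For $n\geq1$ write $f=f(y,z)$ with $y\in X_1$, and let $S_v'$ be the tensor product of the factors acting on $z$. Put $g=E_1f$ and $h=f-g$, so that
\[
S_vf=S_v'g+W_{v,1}S_v'h .
\]
Define a function of $z$ with values in $\mathcal H\oplus L^2(X_1;\mathcal H)$ by $\tilde f(z)=(g(z),\tau^{1/2}h(\cdot,z))$. The first bound in \eqref{small} gives
\[
|S_v'g|^2+C\,\E_y|W_{v,1}S_v'h|^2\leq|S_v'g|^2+\tau\,\E_y|S_v'h|^2=|S_v'\tilde f|^2 .
\]
By \eqref{upper} and the second bound in \eqref{small}, for every $z$ we have
\[
\E_y\|(S_vf)_v\|_{\ell^\rho}^r\leq\|(S_v'\tilde f)_v\|_{\ell^\rho}^r+\tau\,\E_y\|(S_v'h)_v\|_{\ell^\rho}^r .
\]
Average over $z$, and apply the induction hypothesis to $\tilde f$ and to each $h(y,\cdot)$. The result is at most
\[
\E_z\big[(|g|^2+\tau\,\E_y|h|^2)^{r/2}+\tau\,\E_y|h|^r\big],
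\]
which is at most $\|f\|_{L^r}^r$ by \eqref{lower}.
\end{proof}

\subsection{Small denominators}
For $R\geq1$ let $\Gamma_R$ be the operator on $\Zh^d$ with the multiplier $\chi(\ord\beta/R)$. The following estimate makes no assumption on the geometry of $V$.

\begin{lemma}\label{lowden}
For every finite set $V\subseteq\Z^d$ and every $R\geq1$,
\begin{equation}\label{lowmax}
\big\|\max_{v\in V}|T_v\Gamma_Rf|\big\|_r\lesssim(R|V|)^\epsilon\|f\|_r .
\end{equation}
Moreover, for every $2\leq t<\infty$,
\begin{equation}\label{IW}
\|\Gamma_Rf\|_t\lesssim_tR^\epsilon\|f\|_t .
\end{equation}
\end{lemma}

The second bound is a form of the Ionescu--Wainger theorem for canonical fractions \cite{KMPWW}. Here it comes out of the same argument as the first.

\begin{proof}
For $\operatorname{Re}\zeta=\epsilon$ let $\Lambda_\zeta$ have the multiplier $\ord\beta^{-\zeta}$. Mellin inversion gives
\[
\Gamma_R=\frac1{2\pi i}\int_{\operatorname{Re}\zeta=\epsilon}\widetilde\chi(\zeta)R^\zeta\Lambda_\zeta\,d\zeta,\qquad\widetilde\chi(\zeta)=\int_0^\infty\chi(x)x^{\zeta-1}\,dx,
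\]
and $\widetilde\chi$ decays rapidly on this line. Let $\rho=\max(r,1/\epsilon)$, so that $\max_v|a_v|\leq|V|^\epsilon\|a\|_{\ell^\rho}$. For \eqref{lowmax} it suffices to show, uniformly in $\operatorname{Im}\zeta$, that
\begin{equation}\label{sobolev}
\|(T_v\Lambda_\zeta f)_v\|_{L^r(\ell^\rho)}\lesssim\|f\|_r .
\end{equation}

The function $f$ lives on a finite product of groups $(\Z/p^{j_p}\Z)^d$. Let $\Delta_{p,j}$ be the projection onto the characters of $\Z_p^d$ of order exactly $p^j$. For $j\geq1$ it is a difference of two conditional expectations. Since the order is multiplicative over the primes,
\[
T_v\Lambda_\zeta=\bigotimes_p(E_p+W_{v,p}),\qquad W_{v,p}=\sum_{j\geq1}p^{-j\zeta}\,T_{v,p}\Delta_{p,j}.
\]
Consider the map $(F_v)_v\mapsto(T_{v,p}F_v)_v$ on functions defined modulo $p^j$. It is a contraction on $L^r(\ell^r)$. On $L^r(\ell^\infty)$ it has norm $O((\log2p^j)^4)$, by Lemma \ref{local} applied to $\max_v|F_v|$. The latter bound holds on $L^r(\ell^\rho)$ by interpolation, and it extends to Hilbert space valued functions by positivity. Both norms in \eqref{small} are therefore at most a constant times
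\[
\sum_{j\geq1}p^{-j\epsilon}(\log2p^j)^4 .
\]
This sum is finite and tends to zero as $p\to\infty$. So Lemma \ref{tensor} applies to the product over all primes beyond a bound depending only on $d,P,r,\epsilon$. Each of the $O(1)$ remaining factors acts boundedly on $L^r(\ell^\rho)$. This proves \eqref{sobolev}.

For \eqref{IW}, repeat the argument with a one-element index set, with $r=\rho=t$, and with the identity in place of $T_{v,p}$.
\end{proof}

\subsection{Large denominators}
We now prove \eqref{split} and \eqref{splitbounds}, which imply Lemma \ref{finite}. For $u\in U$ let $\Theta_u$ have the multiplier $\chi(\ord{u\cdot\beta}/H^2)$. A change of variables in $GL_d(\Z)$ takes $u$ to the first basis vector and turns $\Theta_u$ into the one-dimensional operator $\Gamma_{H^2}$. So by \eqref{IW} it has norm $O_t(A^\epsilon)$ on $L^t$ for $2\leq t<\infty$. Put $R=A^d(2H^2)^d$ and, for $v=mu$,
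\[
\Gamma=\Gamma_R,\qquad\Gamma_u'=\Theta_u(1-\Gamma),\qquad\mathcal E_v=T_v(1-\Theta_u)(1-\Gamma).
\]
Then \eqref{split} holds, and the bound for $T_v\Gamma$ is \eqref{lowmax}.

On the support of the multiplier of $\mathcal E_v$ we have $\ord{v\cdot\beta}\geq H^2/A\geq H$. Hence $\mathcal E_v$ has norm $O(H^{-c})$ on $L^2$. Its norm on $L^{2r}$ is $O(A^\epsilon)$, so its norm on $L^r$ is $O(A^\epsilon H^{-c/(r-1)})$. The maximum over $v$ costs at most $|V|^{1/r}\leq H^{c/r}$, which gives the bound for $\mathcal E_v$.

For the last bound, let $\widetilde\Theta_u$ have the multiplier $\chi(\ord{u\cdot\beta}/(2H^2))$, so that $\Gamma_u'=\widetilde\Theta_u\Gamma_u'$. After the same change of variables, the case $d=1$ of \eqref{lowmax} gives
\[
\Big\|\max_{1\leq|m|\leq A}|T_{mu}\Gamma_u'f|\Big\|_r\lesssim A^\epsilon\|\Gamma_u'f\|_r .
\]
If $\ord{u\cdot\beta}\leq2H^2$ for $d$ independent $u\in U$, then $\ord\beta\leq R$ by \eqref{cramer}. So at most $K$ of the multipliers of $\Gamma_u'$ are non-zero at any $\beta$. Thus
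\[
\sum_{u\in U}\|\Gamma_u'f\|_2^2\leq K\|f\|_2^2,\qquad\Big(\sum_{u\in U}\|\Gamma_u'f\|_t^t\Big)^{1/t}\lesssim_t|V|^{1/t}A^\epsilon\|f\|_t .
\]
Interpolating with $t>\max(r,1/\epsilon)$ gives $\sum_u\|\Gamma_u'f\|_r^r\lesssim A^\epsilon K\|f\|_r^r$. This proves \eqref{splitbounds} and Lemma \ref{finite}.

\section{Proof of Theorem \ref{converse}}
Both parts of the proof use the following observation. Given $x_1,\dots,x_N\in\Z^d$ and $q\geq1$, there are vectors
\begin{equation}\label{greedy}
v_i\in x_i+q\{0,1,\dots,N^d\}^d,\qquad1\leq i\leq N,
\end{equation}
in general position. To see this, choose them in order. At each step one must avoid at most $N^{d-1}$ proper subspaces, and each contains at most $(N^d+1)^{d-1}$ of the $(N^d+1)^d$ candidates.

\subsection{The $p$-adic obstruction}
Choose an algebraic number $z$ at which the maximum defining $\kappa$ is attained. The field $\Q(z)$ embeds in $\Q_p$ for infinitely many $p$. We may therefore fix $p$ and an embedding with $z\in\Omega_p$ and $P(z)\in\Z_p^\times$. Let $j\geq1$ and $q=p^{\kappa j}$. Taylor expansion at $z$ shows that
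\[
n\equiv z\pmod{p^j}\quad\Longrightarrow\quad P(n)\equiv P(z)\pmod q .
\]
For all large $k$, this residue class has mass at least $\frac12p^{-j}$ with respect to the weights $2^{-k}w(n)$, $n\leq2^k$. In the prime case this is the prime number theorem in progressions.

By \eqref{greedy} there is a set $V$ in general position which meets every class of $(\Z/q\Z)^d$ and has $A\leq q^{O(1)}$. For every $x\in\Z^d$ there is $v\in V$ with $P(z)v\equiv x\pmod q$. Hence $\mathcal A_{V,k}\mathbf 1_{q\Z^d}\geq\frac12q^{-1/\kappa}$ everywhere. Truncating $\mathbf 1_{q\Z^d}$ to large balls, we obtain
\[
\liminf_{k\to\infty}\|\mathcal A_{V,k}\|_{\ell^r\to\ell^r}\geq\tfrac12q^{d/r-1/\kappa}.
\]
Letting $j\to\infty$ shows that $r\geq d\kappa$.

\subsection{The real obstruction}
Let $\delta<1/2$ and let $\omega_1,\dots,\omega_N$ be a $\delta$-net of the unit sphere with $N\lesssim\delta^{1-d}$. Put $\lambda=\lceil2dN^d/\delta\rceil$. By \eqref{greedy} with $q=1$ there is a set $V=\{v_i\}$ in general position with $|v_i/\lambda-\omega_i|\leq\delta$. We may take $A=2\lambda\leq\delta^{-O(1)}$.

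Let $F\geq0$ be continuous and compactly supported on $\R^d$. Put $R_k=a_D\lambda2^{Dk}$ and $f_k(x)=F(x/R_k)$. Using the prime number theorem in the prime case, we have
\[
\lim_{k\to\infty}\mathcal A_{V,k}f_k(\lfloor R_ky\rfloor)=\max_i\int_0^1F(y-t^Dv_i/\lambda)\,dt\geq\frac1D\max_i\int_0^1F(y-tv_i/\lambda)\,dt .
\]
By Fatou's lemma and the hypothesis, the last maximal operator has norm $O(\delta^{-\epsilon})$ on $L^r(\R^d)$. Each half of a tube in the definition of $\mathcal N_\delta F(y)$ lies within $4\delta$ of one of the segments $\{y-tv_i/\lambda:0\leq t\leq1\}$. So $\mathcal N_\delta F$ is at most a constant times this operator applied to the averages of $F$ over balls of radius $5\delta$. This proves $\mathrm N(d,r)$.

\appendix

\section{Circle method approximation}\label{app:circle}
We first indicate the sources of Lemma \ref{circle}. The integer case is in Bourgain \cite{Bo2}, and the prime case with $P(n)=n$ is in \cite{MTZK}. In general one uses \eqref{gauss} together with two classical estimates, valid for every sufficiently large constant $B$:
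\begin{itemize}
\item if $\alpha=a/q+\theta$ with $q\leq k^B$ and $|\theta|\leq k^B2^{-Dk}$, then $m_k(\alpha)=G(a/q)\Phi(2^{Dk}\theta)+O(k^{-2})$;
\item for all other $\alpha$ one has $m_k(\alpha)=O(k^{-2})$.
\end{itemize}
In the prime case these follow from the Siegel--Walfisz theorem and \cite[Theorem 10]{Hua}. See \cite{Tr} for these estimates and for \eqref{gauss}.

For fixed $s$ the terms of $m_{k,s}$ have disjoint supports, and $|\Phi(\theta)|\lesssim|\theta|^{-1/D}$. So the terms of $\sum_sm_{k,s}(\alpha)$ with $q>k^B$ or $|\alpha-a/q|>k^B2^{-Dk}$ add up to $O(k^{-cB}+k^{-B/D})$. This gives \eqref{approx}. Bourgain's multi-frequency maximal inequality \cite[Section 4]{Bo2} and \eqref{gauss} bound the operator in \eqref{tail} by $O((s+1)^22^{-cs})$. One then decreases $c$.

\begin{proof}[Proof of Lemma \ref{model}]
Put $L_0=Q^{10}$ and
\[
h_k(x)=\int_0^1\psi_{L_0}(x-a_D2^{Dk}t^D)\,dt,\qquad\text{so that}\qquad\widehat{h_k}(\theta)=\Phi(2^{Dk}\theta)\widehat\psi(L_0\theta).
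\]
Let $I_L=\frac1{2L}\mathbf 1_{[-L,L]}$. The density of $t^D$ on $[0,1]$ is non-increasing, so the law of $a_D2^{Dk}t^D$ is at most twice an average of the $I_L$. Also
\[
\psi_{L_0}\lesssim\sum_{j\geq0}2^{-j}I_{2^jL_0},\qquad I_L*I_{L'}\lesssim\psi_{2\max(L,L')} .
\]
Hence $h_k$ is at most a constant times an average of the functions $\psi_L$ with $L\geq L_0$. For $f\geq0$ and $v\in V$ it follows that
\[
\sum_n\nu(n)h_k(n)f(x-nv)\lesssim\mathcal B_Vf(x).
\]

The kernel $\nu h_k$ has the multiplier $\widetilde m_k(\alpha)=\sum_{a\in\Z}G(a/Q)\widehat{h_k}(\alpha-a/Q)$. We claim that
\begin{equation}\label{error}
\big\|\sup_{k\geq k_0}|\F^{-1}((m_k-\widetilde m_k)\widehat g)|\big\|_{\ell^2(\Z)}\lesssim H^{-c}\|g\|_{\ell^2(\Z)} .
\end{equation}
By \eqref{approx} and \eqref{tail} we may replace $m_k$ by $\sum_{2^s<H}m_{k,s}$. Every fraction in this sum also occurs in $\widetilde m_k$. At distance $|\theta|$ from that fraction, the two corresponding terms differ by
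\[
O\big(2^{-k}|\theta|^{-1/D}\min(1,L_0|\theta|)\big)=O(2^{-k}L_0).
\]
There are at most $H^2$ such fractions modulo one, and $2^{k_0}\geq Q^{20}$. So these differences contribute $O(H^{-1})$ after summation over $k\geq k_0$.

The remaining part of $\widetilde m_k$ factors as
\[
\Big(\sum_{a\in\Z}\widehat{h_k}(\alpha-a/Q)\Big)\Big(\sum_{a:\,\ord{a/Q}\geq H}G(a/Q)\mathbf 1_{|\alpha-a/Q|\leq1/L_0}\Big).
\]
The second factor does not depend on $k$ and is $O(H^{-c})$. The first has the kernel $Q\mathbf 1_{Q\Z}h_k$, so it is controlled by the Hardy--Littlewood maximal function on the cosets of $Q\Z$. This proves \eqref{error}.

Apply \eqref{error} on each coset of $\Z v$ and sum the squares over $v$. Since $|V|\leq H^c$, the supremum of the errors over $v\in V$ and $k\geq k_0$ has norm $O(1)$ on $\ell^2(\Z^d)$. It also has norm $O(1)$ on $\ell^\infty(\Z^d)$, because both kernels are non-negative with total mass $O(1)$. Interpolation proves the lemma.
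\end{proof}

\section{Proof of Lemma \ref{real}}\label{app:real}
For $d=1$ this is the Hardy--Littlewood theorem, so let $d\geq2$. For $\omega=u/|u|$, $u\in U$, and $j\in\Z$, let $R_{\omega,j}$ have the multiplier $\widehat\psi(2^j\omega\cdot\xi)$. For $F\geq0$ we have $M_VF\lesssim\max_\omega\sup_jR_{\omega,j}F$. Let $S_\lambda$ have the multiplier $\chi(|\xi|/\lambda)$ and put $\delta=(2d^2A^d)^{-1}$. At scale $j$ we decompose
\[
F=S_{2^{-j}}F+F_j+(1-S_{2^{-j}/\delta})F,\qquad F_j=(S_{2^{-j}/\delta}-S_{2^{-j}})F .
\]
The first term contributes at most a constant times the Hardy--Littlewood maximal function $M_{\mathrm{HL}}F$.

For the second term, note that $F_j=S_{2^{1-j}/\delta}F_j$. The kernel of $R_{\omega,0}S_{2/\delta}$ is bounded by a constant times
\[
\delta^{1-d}\big(1+|y\cdot\omega|+\delta^{-1}|y-(y\cdot\omega)\omega|\big)^{-d-1}.
\]
This is dominated by the sum over $i\geq0$ of $2^{-i}$ times the normalized indicator of the centered tube with direction $\omega$, length $2^i$ and radius $2^i\delta$. By $\mathrm N(d,r)$ and scaling, $\|\max_\omega|R_{\omega,j}F_j|\|_r\lesssim\delta^{-\epsilon}\|F_j\|_r$. Interpolation between $L^2$ and $L^\infty$ gives $\sum_j\|F_j\|_r^r\lesssim\log(1/\delta)\|F\|_r^r$. So the second term contributes $O(A^\epsilon\|F\|_r)$.

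The multiplier of $R_{\omega,j}(1-S_{2^{-j}/\delta})$ is supported in the cone $\{|\omega\cdot\xi|\leq\delta|\xi|\}$. If $\xi$ lies in the cones of $d$ independent vectors of $U$, then \eqref{cramer} gives $|\xi|\leq d^2A^d\delta|\xi|$, so $\xi=0$. Hence the Fourier projections $F_\omega$ of $F$ to these cones satisfy $\sum_\omega\|F_\omega\|_2^2\leq K\|F\|_2^2$. Moreover,
\[
\sup_j|R_{\omega,j}(1-S_{2^{-j}/\delta})F|\lesssim M_{\{\omega\}}M_{\mathrm{HL}}F_\omega .
\]
The maximal operator given by the third term therefore has norm $O(K^{1/2})$ on $L^2$. It has norm $O(1)$ on $L^\infty$, and so $O(K^{1/r})$ on $L^r$. This proves the lemma.

\end{document}
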